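\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\HH}{{\bf H}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cB}{{\cal B}}
\newcommand{\sA}{{\sf A}}
\newcommand{\sB}{{\sf B}}
\newcommand{\sK}{{\sf K}}
\newcommand{\sL}{{\sf L}}
\newcommand{\sJ}{{\sf J}}
\newcommand{\bg}{{\rm b}}
\newcommand{\pa}{\partial}
\newcommand{\lx}{\lessapprox}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\pf}{\noindent{\bf Proof:} }
\begin{document}

\title{\bf Global solutions down to $L^2\times H^{-1}$ for the 1D Zakharov system and the threshold for uniqueness}
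\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global solutions of the 1-dimensional Zakharov system for all data in $L^2\times H^l\times H^{l-1}$, $-1\le l<-1/2$, and prove uniqueness and continuous dependence for generic data and for all wave data in $W^{-1,1}\times W^{-2,1}$. The exponent $-1$ is optimal, and for each of these $l$ uniqueness fails on a dense set of data. The solutions are obtained from a gauge transformation and local smoothing, the counterexamples from a cascade of three-wave instabilities.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
We study the Zakharov system on the line,
\begin{align}
iu_t+u_{xx}&=nu,\label{Z1}\\
n_{tt}-n_{xx}&=(|u|^2)_{xx},\label{Z2}
\end{align}
for $t\ge0$, with $u$ complex and $n$ real. The data $(u,n,n_t)(0)=(u_0,n_0,n_1)$ are of arbitrary size in
$$\HH^l:=L^2({\bf R})\times H^l({\bf R})\times H^{l-1}({\bf R}).$$
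Data in $H^\infty$ have global solutions in $H^\infty$ (\cite{GTV},\cite{CHT}), which we call smooth. A {\em solution in} $\HH^l$ is a limit of smooth solutions $(u,n,n_t)$ in $C^0([0,T],\HH^l)$ for all $T$. Our results cover every $l<-1/2$.
\begin{itemize}
\item For $-1\le l<-1/2$ every datum has a global solution. The problem is globally well-posed in $\HH^l\cap(L^2\times W^{-1,1}\times W^{-2,1})$, which allows all compactly supported wave data in $H^l\times H^{l-1}$ and all finite measures. Uniqueness and continuous dependence also hold on a dense $G_\delta$ subset of $\HH^l$ (Theorem \ref{T1}).
\item For $l<-1$ the solution map has no limit at any datum with $u_0\ne0$ (Theorem \ref{T2}).
\item Uniqueness cannot be extended to all data. For every $-1\le l<-1/2$ a dense set of data has two solutions which separate instantly (Theorem \ref{T3}).
\end{itemize}

Pecher \cite{P1} proved global well-posedness in $H^s\times L^2\times\dot H^{-1}$ for $9/10<s<1$, and later \cite{P2} for $(u_0,n_0)\in H^s\times H^{s-1}$, $5/6<s<1$. The lowest regularity known to us is due to Colliander, Holmer and Tzirakis \cite{CHT}, who proved global well-posedness in $\HH^{-1/2}$. This is the corner of the local theory of Ginibre, Tsutsumi and Velo \cite{GTV}; see also \cite{S}, and \cite{P3} for Fourier--Lebesgue spaces. Holmer \cite{H} showed that the solution map on $\HH^l$ is not $C^2$ for $l<-1/2$ and not uniformly continuous for $l<-3/2$. Neither fact excludes well-posedness, and the case $u_0\in L^2$, $l<-1/2$ is also left open by the norm inflation results of Grube (\cite{G}, Remark 1.2).

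We borrow several ideas. The globalization by mass conservation follows \cite{CHT}. The linear estimates are variants of the smoothing estimates of \cite{KPV} and the boundary forcing estimates of \cite{CK}. The compactness proof uses the Miura factorization \cite{KPST} and, in the spirit of \cite{KV}, a resolvent to measure high frequencies. The instability behind Theorem \ref{T3} is known in physics as stimulated Brillouin scattering; see \cite{LT} for instabilities of this kind. We use the expansions of resonant geometric optics \cite{JMR} and the integrability of the three-wave system \cite{ZM}, with a Lax operator of the type found in \cite{KSS}. Non-uniqueness through a lacunary cascade coming from infinite frequency was obtained for the Navier--Stokes equations in \cite{CP}, by a different mechanism.

Sections 1--3 contain the existence theory. A gauge transformation replaces $nu$ by terms which contain only a primitive of $n$, and local smoothing recovers the lost derivative. Sections 4--8 contain the counterexample. We build an amplifier at frequency $N$ whose gain exceeds every power of $N$, and let its output supply the input of a previous amplifier of much lower frequency.

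We fix some notation. $\|\cdot\|$ is the spatial $L^2$-norm. $P_{\le N}=1-P_{>N}$ is a smooth Fourier cut-off, equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$. $W^{-k,1}$ consists of the sums of derivatives of order $\le k$ of $L^1$-functions. For $I=[0,T]$, $T\le1$, and a space $E$ of functions on $I$ put
$$\|f\|_{L^p_\pm E}:=\big\|\,\|f(t,y\pm t)\|_{E_t}\big\|_{L^p_y},$$
$$S:=L^\infty_+L^2\cap L^\infty_-L^2,\qquad S':=L^\infty_+H^{1/4}\cap L^\infty_-H^{1/4}\cap L^\infty_tL^2_x .$$
Here $H^{1/4}(I)$ is normed through extension by zero, and $W^{1,1}(I)$ by $|f(0)|+\|f'\|_{L^1}$. Characteristic functions of intervals, hence also functions in $W^{1,1}$, are multipliers of $H^{1/4}$, uniformly in $T$. Convolution in $x$ with an integrable kernel is bounded in all these norms. Sobolev's and H\"older's inequalities give
\begin{equation}\label{Ho}
\begin{aligned}
\|v\|_S&\lesssim T^{1/4}\|v\|_{S'},&\|Fv\|_{L^1_\pm L^2}&\le\|F\|_{L^2_\pm L^\infty}\|v\|_{L^2_{xt}},\\
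\|uv\|_{L^2_\pm L^1}&\le\|u\|_S\|v\|_{L^2_{xt}},\quad&\|Fv\|_{L^2_{xt}}&\le\|F\|_{L^2_\pm L^\infty}\|v\|_S .
\end{aligned}
\end{equation}

\section{Linear estimates}
Let $\cI f(t)=\int_0^te^{i(t-s)\pa_x^2}f(s)\,ds$.
\begin{prop}\label{lin}
Uniformly for $T\le1$,
\begin{align}
\|e^{it\pa_x^2}\phi\|_S&\lesssim\|\phi\|_{H^{-1/2}},&\|e^{it\pa_x^2}\phi\|_{S'}&\lesssim\|\phi\|,\label{l1}\\
\|\pa_x\cI f\|_S&\lesssim\|f\|_{L^1_\pm L^2},&\|\pa_x\cI f\|_{S'}&\lesssim\|f\|_{L^1_\pm H^{1/4}},\label{l2}\\
\|\cI f\|_S&\lesssim T^{1/2}\|f\|_{L^1_\pm L^2},&\|\cI f\|_{S'}&\lesssim T^{1/4}\|f\|_{L^1_\pm L^2}.\label{l3}
\end{align}
\end{prop}
\pf Let $s\in\{0,\frac14\}$ and $x(t)=y+ct$, $|c|\le2$. The trace of $e^{it\pa_x^2}\phi$ on this line has $H^s(I)$-norm $\lesssim\|\phi\|_{H^{2s-1/2}}$. For frequencies $|\xi|\ge4$ this follows from the substitution $\lambda=\xi^2-c\xi$ and Plancherel, and the remaining part is bounded and Lipschitz. This gives (\ref{l1}).

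By Minkowski's inequality, a translation and a Galilean transformation, it suffices for (\ref{l2}),(\ref{l3}) to estimate $z=\cI(h(t)\delta(x))$ and $z_x$ in $L^\infty_tL^2_x$ and on such lines, where ${\rm supp}\,h\subset I$. By Plancherel, $\|z_x(t)\|$ and $\|z(t)\|$ are multiples of the norms of $1_{[0,t]}h$ in $\dot H^{1/4}$ and $\dot H^{-1/4}$, and
$$\|h\|_{\dot H^{-1/4}}\lesssim\|h\|_{L^{4/3}}\le T^{1/4}\|h\|_{L^2}.$$
For the traces we use
$$z(t,x)=\frac1{4\pi}\int e^{-i\lambda t+ik|x|}\,\frac{\hat h(\lambda)}{k}\,d\lambda,\qquad\hat h(\lambda)=\int e^{i\lambda t}h\,dt,$$
where $k=\sqrt\lambda$ for $\lambda>0$ and $k=i\sqrt{|\lambda|}$ for $\lambda<0$. We may restrict to an interval on which, say, $x(t)>0$, and we split the integral smoothly into three parts.

The part $|\lambda|\lesssim1$ of $z$ and of $z_x$ is bounded and Lipschitz with norm $\lesssim\|h\|_{L^1}$. The part $\lambda\gtrsim1$ of $z_x$ coincides with a free solution whose datum has $H^{2s-1/2}$-norm $\lesssim\|h\|_{H^s}$. The trace of the part $\lambda\lesssim-1$ of $z_x$ is a pseudodifferential operator applied to $h$. Up to the cut-off its symbol is a multiple of $\vartheta(|\lambda|^{1/2}x(t))$, where $\vartheta$ is a Schwartz function equal to $e^{-x}$ for $x\ge0$. These symbols are bounded in $S^0_{1,1/2}$ uniformly in $y$, so the operators are bounded on $H^s$. For the last two parts of $z$ itself we replace $\hat h$ by $\hat h/k$ and take $s=\frac14$, which gives the bound $\|h\|_{H^{-1/4}}$. The first estimate in (\ref{l3}) follows from the second and (\ref{Ho}).

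\section{Decomposition of data and a priori bounds}
Let $a$ be the free wave with data $P_{\le1}(n_0,n_1)$, and put $F_\pm(0)=\frac12P_{>1}(\pa_x^{-1}n_0\mp\pa_x^{-2}n_1)$. With $F=F_++F_-$ the problem is equivalent to
\begin{equation}\label{sys}
iu_t+u_{xx}=(a+F_x)u,\qquad(\pa_t\pm\pa_x)F_\pm=\mp\tfrac12|u|^2,
\end{equation}
where $n=a+F_x$. Note that $F_t=-(F_+-F_-)_x$.

For dyadic $N\ge1$ put $G_\pm=P_{>N}F_\pm$, $G=G_++G_-$, $\Phi=\pa_x^{-1}G$ and $v=e^\Phi u$. Then $\|\Phi\|_{L^\infty}\lesssim N^{-1/2}\|G\|$, and a direct computation gives
\begin{equation}\label{gauge}
iv_t+v_{xx}=2(Gv)_x+(a+q)v,\qquad q=P_{\le N}F_x-i(G_+-G_-)-G^2 .
\end{equation}
We measure the high frequencies of the wave by
$$\beta_N:=\sum_\pm\big(\|P_{>N}F_\pm\|_{L^2_\pm L^\infty}+N^{-1}\|\pa_xP_{\le N}F_\pm\|_{L^2_\pm L^\infty}\big),$$
and we write $\beta_N^0$ for the same expression formed with the $L^2$-norms at $t=0$.

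\begin{prop}\label{apr}
Let $\mu=\|u_0\|$, $B\ge1+\mu+\|a\|_{L^\infty([0,1]\times{\bf R})}+\sum_\pm\|F_\pm(0)\|$ and $T=c_0B^{-4}$, with a small absolute constant $c_0$. Smooth solutions of (\ref{sys}) satisfy on $I$
\begin{gather}
\|u\|_S\lesssim T^{1/4}\mu,\qquad\sum_\pm\|F_\pm\|_{L^2_\pm L^\infty}\le\sum_\pm\|F_\pm(0)\|+CT^{3/4}\mu^2\le2B,\label{a1}\\
\|P_{>N}u\|_S+\beta_N\le C_B\Big(N^{-1/2}+\sum_{M\le N}(M/N)^{3/4}\beta_M^0\Big),\label{a2}
\end{gather}
where the sum is over dyadic $M\ge1$.
\end{prop}
\pf By continuity in $T$ we may assume the bound $2B$ in (\ref{a1}), so that $\beta_N\lesssim B$. For $N\ge B^2$ the function $\Phi$ is bounded, and mass conservation gives $\|v(t)\|\lesssim\mu$. We apply Proposition \ref{lin} and (\ref{Ho}) to (\ref{gauge}), with $av\in L^1_tL^2_x$ and $G^2\le2G_+^2+2G_-^2$:
$$\|v\|_S\lesssim T^{1/4}(1+TB)\mu+(1+T^{1/2}N)\beta_NT^{1/2}\mu+T^{1/2}B^2\|v\|_S .$$
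The choice $N\sim B^2$ gives $\|u\|_S\lesssim T^{1/4}\mu$. Hence $\||u|^2\|_{L^2_\pm L^1}\lesssim T^{3/4}\mu^2$. Integration along the characteristics proves (\ref{a1}) and improves the assumed bound.

Next we apply $P_{>N}$ to (\ref{gauge}). The kernel of $P_{>N}\pa_x^{-1}$ has $L^1$-norm $\lesssim N^{-1}$, so (\ref{l2}) gives $\|P_{>N}\cI f\|_S\lesssim N^{-1}\|f\|_{L^1_\pm L^2}$. Together with (\ref{l1}) and $\|u-v\|_S\le C_BN^{-1/2}$ this yields
\begin{equation}\label{a3}
\|P_{>N}u\|_S\le CT^{1/2}\mu\beta_N+C_BN^{-1/2}
\end{equation}
for $N\ge B^2$. For smaller $N$ this is trivial. Since $P_{>4N}|P_{\le N}u|^2=0$, we have $\|P_{>4N}|u|^2\|_{L^2_\pm L^1}\lesssim T^{1/2}\mu\|P_{>N}u\|_S$. Therefore
$$\beta_N\le\beta_N^0+C_BN^{-1/2}+CT\mu^2\sum_{M\le N}(M/N)\beta_M .$$
We multiply by $(N/N_1)^{3/4}$ and sum over $N\le N_1$. The last term is absorbed because $T\mu^2\le c_0$. This and (\ref{a3}) prove (\ref{a2}).

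\medskip
By (\ref{a1}), one step of length $T$ increases $\sum_\pm\|F_\pm\|$ by at most $C\mu^2TB$. Iterating, we get for all $t\ge0$
\begin{equation}\label{growth}
\|n(t)\|_{H^{-1}}+\|n_t(t)\|_{H^{-2}}\le C(1+t)e^{C\|u_0\|^2t}\big(1+\|(u_0,n_0,n_1)\|_{\HH^{-1}}\big).
\end{equation}

\section{Global solutions}
\begin{prop}\label{comp}
Let $-1\le l<-1/2$. A family of smooth solutions whose data are precompact in $\HH^l$ is precompact in $C^0([0,T],\HH^l)$ for every $T$.
\end{prop}
\pf By (\ref{growth}) it suffices to take $T$ as in Proposition \ref{apr}. All limits below are uniform over the family and over $t\in I$. By (\ref{a2}), $\|P_{>N}u\|_S\to0$ as $N\to\infty$. We have to show that no mass escapes to large frequencies or to large $|x|$.

Let $\varphi=1$, or let $\varphi$ be a smooth cut-off at scale $R\ge1$ to the region $|x|\ge R$. Put $\tilde u=\varphi u$ and $\Gamma=\pa_x-F$. Then $\|P_{>N}\tilde u\|_S\to0$ uniformly in $R$, and
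$$i\tilde u_t=(\Gamma^*\Gamma+a-F^2)\tilde u+f,\qquad f=2(\varphi'u)_x-\varphi''u .$$
For large $\kappa$ define $\psi=(1+\kappa^{-2}\Gamma^*\Gamma)^{-1}\tilde u$, $\chi=\kappa^{-1}\Gamma\psi$ and $Q=\int\tilde u\bar\psi\,dx=\|\psi\|^2+\|\chi\|^2$. Then
\begin{gather}
\psi_x=F\psi+\kappa\chi,\qquad\chi_x=-F\chi-\kappa(\tilde u-\psi),\label{ode}\\
\|\tilde u\|^2-Q=\|\tilde u-\psi\|^2+\|\chi\|^2=\min_{\phi\in H^1}\big(\|\tilde u-\phi\|^2+\kappa^{-2}\|\Gamma\phi\|^2\big),\label{var}
\end{gather}
and $\|\psi\|_{H^1}\le C_{B,\kappa}$. Using $\Gamma_t=(F_+-F_-)_x$ and (\ref{ode}) we find
\begin{equation}\label{dQ}
\begin{split}
\frac12\frac{dQ}{dt}={}&\int(F_+-F_-)\big(|\chi|^2-\re\bar\psi(\tilde u-\psi)\big)\,dx\\
&+\im\int\big(\kappa^{-1}a_x\chi-F^2(\tilde u-\psi)+f\big)\bar\psi\,dx .
\end{split}
\end{equation}
Inverting $\pa_x\mp\kappa$ in the equations for $\psi-P_{\le N}\tilde u\pm\chi$ gives
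$$|\psi-P_{\le N}\tilde u|+|\chi|\lesssim e^{-\kappa|\cdot|}*\big(|F\psi|+|F\chi|+|\pa_xP_{\le N}\tilde u|+\kappa|P_{>N}\tilde u|\big).$$
By (\ref{Ho}) the right side has $S$-norm at most
$$C_B\kappa^{-1/2}(\|\psi\|_S+\|\chi\|_S+N)+C\|P_{>N}\tilde u\|_S .$$
With $N\sim\kappa^{1/4}$ we conclude that $\|\tilde u-\psi\|_S+\|\chi\|_S\to0$ as $\kappa\to\infty$. Now (\ref{dQ}) and (\ref{Ho}) show
\begin{equation}\label{Qc}
|Q(t)-Q(0)|\le o(1)+C_{B,\kappa}R^{-1}\qquad(\kappa\to\infty),
\end{equation}
where the last term is absent for $\varphi=1$.

Take $\varphi=1$. At $t=0$ the quantity (\ref{var}) tends to zero, because the data are precompact. By (\ref{Qc}) and mass conservation it does so for all $t\in I$. As $\psi$ is bounded in $H^1$ for fixed $\kappa$, it follows that $\|P_{>N}u(t)\|\to0$. Consequently (\ref{var}) tends to zero for the cut-offs too, uniformly in $R$, and (\ref{Qc}) gives $\|\varphi u(t)\|\to0$ as $R\to\infty$.

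For fixed $N$, (\ref{gauge}) bounds $\pa_tP_{\le N}v$ in $L^2_{xt}$, and $\|u-P_{\le N}v\|\to0$ as $N\to\infty$. So the family is equicontinuous in time, and $u$ is precompact in $C^0(I,L^2)$. By (\ref{Ho}), convergence of $u$ in this space implies convergence of $|u|^2$ in $L^2_\pm L^1$. Hence $F_\pm$ is precompact in $L^2_\pm L^\infty$. Finally, if $0<l+1<\frac12$, then (\ref{a2}) and Young's inequality give $\sum_{N\ge N_1}N^{2(l+1)}\beta_N^2\to0$ as $N_1\to\infty$. Thus $F_\pm$ is precompact in $C^0(I,H^{l+1})$.

\medskip
We call $(u,F_\pm)$ a {\em gauge solution} if, locally in time, $u\in L^\infty_tL^2_x\cap S$, the transport equations in (\ref{sys}) hold, and (\ref{gauge}) holds in Duhamel form for every $N$. Every solution in $\HH^{-1}$ is a gauge solution. Indeed, along an approximating sequence $G$ converges strongly and $Gv$ weakly in $L^2_{xt}$.

\begin{prop}\label{uniq}
If $a$ is bounded and $F_\pm(0)\in L^1\cap L^2$, there is at most one gauge solution with given data.
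\end{prop}
\pf The hypothesis on $F_\pm$ persists in time, so it suffices to argue on a short interval. The transport equations give $F_\pm\in(L^1\cap L^2)_\pm W^{1,1}$ and
$$\|G_\pm\|_{L^1_\pm W^{1,1}}\lesssim\|P_{>N}F_\pm(0)\|_{L^1}+T\|u\|^2_{L^\infty_tL^2_x}.$$
Moreover $|q|\le q_++q_-$ with $q_\pm\in L^1_\pm L^\infty$. Choose first $N$ large and then $T$ small. By (\ref{l2}),(\ref{l3}) the map $v\mapsto\cI(2(Gv)_x+qv)$ has norm $\le\frac12$ on both $S$ and $S'$. The other terms in Duhamel's formula belong to $S'$. Hence $v\in S'$.

For two solutions let $\Delta$ denote differences, and let $\epsilon=\sum_\pm\|\Delta F_\pm\|_{(L^1\cap L^2)_\pm W^{1,1}}$. The same estimates give $\|\Delta v\|_{S'}\le C\epsilon$, hence $\|\Delta u\|_{L^\infty_tL^2_x}\le C\epsilon$, with $C$ independent of small $T$. On the other hand $\epsilon\le CT^{1/2}\|\Delta u\|_{L^\infty_tL^2_x}$ by (\ref{Ho}). So $\epsilon=0$ and $\Delta u=0$ for small $T$.

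\begin{theorem}\label{T1}
Let $-1\le l<-1/2$.

(a) Every datum in $\HH^l$ has a global solution $(u,n,n_t)\in C^0([0,\infty),\HH^l)$. More precisely, every sequence of smooth solutions whose data converge in $\HH^l$ has a subsequence which converges in $C^0([0,T],\HH^l)$ for all $T$. Every solution conserves $\|u(t)\|$, obeys (\ref{growth}), and satisfies (\ref{Z1}),(\ref{Z2}) in distributions, with $nu=\lim_{N\to\infty}(P_{\le N}n)u$.

(b) The problem is globally well-posed in $\HH^l\cap(L^2\times W^{-1,1}\times W^{-2,1})$: the solution is unique, is continuous in time with values in this space, and depends continuously on the data.

(c) The data with exactly one solution form a dense $G_\delta$ subset of $\HH^l$. If data converge in $\HH^l$ to a point of this set, then all their solutions converge, locally uniformly in time.
\end{theorem}
\pf Part (a) follows from Proposition \ref{comp} and (\ref{growth}). To get (\ref{Z1}) let $N\to\infty$ in (\ref{gauge}). The terms containing $G_\pm$ tend to zero, and
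$$\|P_{\le N}F_x\,(v-u)\|_{L^1_{xt}}\lesssim N\beta_N\|u\|_S\|\Phi\|_{L^2_{xt}}\lesssim\beta_N^2\|u\|_S\to0 .$$
Continuous dependence at a point of uniqueness follows from (a) by a diagonal argument.

In (b) we have $F_\pm(0)\in L^1$, so Proposition \ref{uniq} applies. The assertions about the additional norms hold because $a$ and $F_\pm$ are, in $C^0_tL^1_x$, continuous functions of the data and of $u\in C^0_tL^2_x$.

For (c) let $O_j$ be the set of data having a neighbourhood whose smooth solutions form a set of diameter $<1/j$ in $C^0([0,j],\HH^l)$. Each $O_j$ is open. By (a) the points of uniqueness form the set $\bigcap_jO_j$, and by (b) they are dense.

\begin{theorem}\label{T2}
Let $l<-1$. Every datum in $\HH^l$ with $u_0\ne0$ is the limit in $\HH^l$ of smooth data whose solutions $u_j$ have no subsequence converging in $C^0([0,T],L^2)$, for any $T>0$.
\end{theorem}
\pf Fix a smooth solution $(u,F_\pm)$ and a real $\theta\in C_0^\infty$. Add $f_k=\pa_x(k^{-1}\theta\sin kx)$ to $F_+(0)$. This changes the data by $o(1)$ in $\HH^l$. By Proposition \ref{apr} the new solutions $(u^k,F^k_\pm)$ are bounded in $L^2$ on $[0,1]$. Smooth solutions of (\ref{sys}) satisfy
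\begin{equation}\label{en}
\frac d{dt}\int\big(|u_x|^2-\im\bar uu_x+(a+F_x)|u|^2+2(\pa_xF_-)^2\big)dx=\int(a_t+a_x)|u|^2dx ,
\end{equation}
and $|\int F_x|u|^2|\lesssim\|F\|\,\|u\|^{1/2}\|u_x\|^{3/2}$. Hence $u^k$ is bounded in $H^1$, and then so is $\tilde F^k=F^k-f_k$. Here and below $f_k$ and $\theta$ are evaluated at $x-t$. As in (\ref{gauge}), $v=\exp(\pa_x^{-1}f_k)u^k$ solves
$$iv_t+v_{xx}=2(f_kv)_x+(a+\tilde F^k_x-if_k-f_k^2)v .$$
A subsequence converges locally uniformly, while $f_k\rightharpoonup0$ and $f_k^2\rightharpoonup\theta^2/2$. The limit is an $L^\infty_tH^1_x$-solution of (\ref{sys}) with the original data and with $a$ replaced by $a-\theta^2/2$. Such a solution is a gauge solution, so by Proposition \ref{uniq} it is the smooth one.

Now let $\theta=\sqrt{2\lambda}\,\theta_0(\cdot/R)$ with $\theta_0(0)=1$, and let $R\to\infty$. The bounds from Proposition \ref{apr} and (\ref{en}) are uniform in $R$. So the solutions converge weakly to the solution with potential $a-\lambda$, which is $e^{i\lambda t}u$.

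Taking $\lambda=\pi/t$ we see that, for any $0<t\le1$, both $u(t)$ and $-u(t)$ are weakly approximated by solutions with arbitrarily close smooth data. Hence there are smooth data within $1/j$ of the given datum for which $\re\int u_j(1/j)\,\overline{u_0}\,dx\le1/j$. Along a convergent subsequence this integral would tend to $\|u_0\|^2$.

\section{Nonlinear estimates}
From now on $0\le t\le1$, and $n=n_++n_-$ with real $n_\pm$. For $U=(u,n_+,n_-)$ we write the system as $\cL_0U=\cN(U,U)$, where
\begin{align*}
\cL_0U&=\big(u_t-iu_{xx},\,(\pa_t+\pa_x)n_+,\,(\pa_t-\pa_x)n_-\big),\\
\cN(U,U)&=\big(-inu,\,-\tfrac12(|u|^2)_x,\,\tfrac12(|u|^2)_x\big),
\end{align*}
and $\cN$ is symmetric and real-bilinear. The {\em residual} of $W$ is $\cL_0W-\cN(W,W)$. The linearized operator is $\cL_W=\cL_0-2\cN(W,\cdot)$. Its propagator on $\cH=L^2\times H^{-1/2}\times H^{-1/2}$ is denoted by $\Sigma_W(t,s)$, $s\le t$.

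Fix $\delta=10^{-3}$, $b=\frac12+\delta$ and $b'=\frac12-2\delta$. Let $X^{s,b}$ and $X^{s,b}_\pm$ be the Bourgain spaces with Fourier weights $\langle\xi\rangle^s\langle\lambda+\xi^2\rangle^b$ and $\langle\xi\rangle^s\langle\lambda\pm\xi\rangle^b$, restricted to a time interval $J$, which is $[0,1]$ unless specified. Put
$$\cX^s=X^{s,b}\times X_+^{s-1/2,b}\times X_-^{s-1/2,b},$$
define $\cY^s$ in the same way with $-b'$ in place of $b$, and let $\cX=\cX^0$, $\cY=\cY^0$. By \cite{GTV}, Lemma 2.1, for $J=[t_0,t_1]$,
\begin{equation}\label{duh}
\|D\|_{\cX(J)}\lesssim\|D(t_0)\|_{\cH}+|J|^\delta\|\cL_0D\|_{\cY(J)},
\end{equation}
and likewise for $s>0$. We need the estimates of \cite{GTV} with a gain for unbalanced frequencies.

\begin{lemma}\label{bil}
Restrict the two inputs and the output of $\cN$ to inhomogeneous dyadic frequency blocks, of smallest size $N_{\min}$ and largest size $N_{\max}$. Then $\cN:\cX\times\cX\to\cY$ has norm $\lesssim(N_{\min}/N_{\max})^{1/15}$. Consequently $\cN$ is bounded from $\cX\times\cX$ to $\cY$, and from $\cX^s\times\cX^s$ to $\cY^{s+1/20}$ for $s\ge\frac12$.
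\end{lemma}
\pf By duality we consider $\Theta=|\iint n_\pm u_1\bar u_2|$ for $L^2_{xt}$-normalized functions with frequencies $N_0,N_1,N_2$ and modulations $L_0,L_1,L_2$. Schwarz' inequality gives $\Theta^2\lesssim L_1L_2/N_0$ and $\Theta^2\lesssim L_0L_i/N_i$, $i=1,2$. Indeed, the group velocities differ by $\sim N_0$ and $\sim N_i$ when these frequencies are large, and otherwise $\Theta^2\lesssim\min L_j$. Thus
$$\Theta\lesssim(L_0L_1L_2)^{1/3}(N_0N_1N_2)^{-1/6}.$$
If $N_1\sim N_2$, the last factor is $N_0^{-1/2}(N_0/N_1)^{1/3}$. Otherwise $N_0\sim N_{\max}$ and $\max L_j\gtrsim N_0^2$, so $\Theta\lesssim(L_0L_1L_2)^{9/20}N_0^{-1/2-1/15}$. Since $b'>9/20$, we can sum over the $L_j$. The consequences follow by dyadic summation, the two largest frequencies being comparable.

\begin{lemma}\label{poly}
Let $U$ be a smooth solution of $\cL_0U=\cN(U,U)+(-iau,0,0)$ with real $a$ and $n_\pm=\pa_xF_\pm$. Suppose that the $W^{100,1}$-norms of $u(0)$ and $F_\pm(0)$, as well as $\|(0,a,0)\|_{\cX^{98}}$ and $\|a_t\|_{L^\infty}$, are at most $B\ge2$. Then $\|U\|_{\cX^{98}}$ and the $W^{90,1}$-norms of $u(t)$ and $F_\pm(t)$ are at most $B^C$.
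\end{lemma}
\pf The energy $\int(|u_x|^2+n_+^2+n_-^2+(n+a)|u|^2)$ has derivative $\int a_t|u|^2$. This bounds $U$ in $H^1\times L^2\times L^2$ by $B^C$. Then (\ref{duh}) on intervals of length $B^{-C}$ bounds $U$ in $\cX^{1/2}$. Since $(-iau,0,0)=2\cN((0,a,0),U)$, finitely many applications of the last statement of Lemma \ref{bil} give the $\cX^{98}$-bound. The $L^1$-bounds follow from Duhamel's formula and $\|e^{it\pa_x^2}\phi\|_{L^1}\lesssim\|\phi\|_{W^{2,1}}$.

\begin{lemma}\label{wt}
Let $B\ge2$ and let $\varpi>0$ be a function of $t$ with $0\le\varpi'\le B\varpi$. If $\|W\|_{\cX}\le B$ and $\|\Sigma_W(t,s)\|\le B\varpi(t)/\varpi(s)$, then on every interval $[t_0,t_1]$
$$\|D/\varpi\|_{\cX}\le B^C\big(\|D(t_0)\|_{\cH}/\varpi(t_0)+\|(\cL_WD)/\varpi\|_{\cY}\big).$$
\end{lemma}
\pf We have $(\cL_W+\varpi'/\varpi)(D/\varpi)=(\cL_WD)/\varpi$, and this operator has a propagator bounded by $B$. On intervals of length $B^{-C}$ its lower order terms are absorbed in (\ref{duh}). Superposition over these intervals bounds $D/\varpi$ in $L^\infty_t\cH$. A second application of (\ref{duh}) and a partition of unity give the claim.

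\section{The envelope system}
For large $N$ put
\begin{gather*}
A=A_N=e^{\sqrt{\log N}},\qquad\tau=\tau_N=A^{-1/2},\\
\gamma(t)=A^2e^{-At},\qquad w(t)=w_N(t)=\exp(-Ae^{-At}).
\end{gather*}
Thus $w'=\gamma w$, the value $w(0)=e^{-A}$ is smaller than every power of $1/N$, and $1-A^{-1}\le w\le1$ for $t\ge\tau$. We write $f\lx g$ for $f\le A^Cg$, where $C$ depends at most on the number of derivatives under consideration. Note that $A^C=N^{o(1)}$.

Let $c_j=(-1)^{j+1}$, $\xi_j=c_j(N-j)$, $\phi_j=\xi_jx-\xi_j^2t$ and
$$\psi_j=\phi_j-\phi_{j+1}=(2N-2j-1)(c_jx-t).$$
To a finite family $Z=(z_j,g_j)$ of functions of $t$ and $X=x/(2N)$ we associate $\cE Z=(u,n_+,n_-)$ by
$$u=N^{-1/2}\sum_jz_je^{i\phi_j},\qquad n_\pm=\sum_{c_j=\pm1}\big(-ig_je^{i\psi_j}+\mbox{c.c.}\big).$$
To leading order the Zakharov system becomes
\begin{equation}\label{env}
(\pa_t+c_j\pa_X)z_j=\bar g_{j-1}z_{j-1}-g_jz_{j+1},\qquad\pa_tg_j=z_j\bar z_{j+1}.
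\end{equation}
We first construct a wave $(z_1,z_2)$ which has small mass but is intense at $X=0$ for a short time, because $g_1$ confines it. In this section norms refer to the variable $X$.

\begin{lemma}\label{pump}
The subsystem of (\ref{env}) for $(z_1,z_2,g_1)$ has a real solution $(z_1^\bg,z_2^\bg,g_1^\bg)$, supported in $|X|\le3$, which is $\lx1$ with all derivatives and satisfies
$$\|z_1^\bg\|+\|z_2^\bg\|\lesssim A^{-5},\qquad z_2^\bg(t,0)=\sqrt2\,\gamma(t)+O(A^{-1}).$$
The linearized subsystem has a propagator of norm $\lx1$ on $L^2$.
\end{lemma}
\pf With $z=(z_1,z_2)^T$, $g=g_1$ and $\sJ={\rm diag}(1,-1)$ the subsystem reads
$$z_t=\sA z,\qquad\sA_t=-\tfrac12[\sJ,zz^*],\qquad\sA=-\sJ\pa_X+\begin{pmatrix}0&-g\\\bar g&0\end{pmatrix}.$$
We begin with a solution of the first equation for time independent $g$. Let $\ell=A^{-14}$ and $\varsigma(X)=\varsigma_0(X/\ell)$. Here $\varsigma_0$ is smooth, odd and nondecreasing, with $\varsigma_0'(0)>0$ and $\varsigma_0=1$ on $[1,\infty)$. Put
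$$\rho=\frac{\varsigma'}{2A}+\Big(\frac{\varsigma'^2}{4A^2}+\varsigma^2\Big)^{1/2},\qquad\Theta=\int_0^X\frac\varsigma\rho,\qquad\tilde g=-\frac{\rho'}{2\rho},$$
$$\tilde z_{1,2}=\big(\rho^{1/2}\pm\varsigma\rho^{-1/2}\big)E(t-\Theta),$$
where $E(t)=\sqrt{2/\rho(0)}\,\gamma(t)$ for $t\ge-1/A$, cut off smoothly at scale $1/A$ so as to vanish for $t\le-2/A$. The equation $\tilde z_t=\sA\tilde z$ with $g=\tilde g$ reduces to
$$(\rho-\varsigma^2/\rho)E'+\varsigma'E=0 .$$
This holds for $|X|\le\ell$, where $|\Theta|\le\ell$ and hence $E'=-AE$. It also holds for $|X|\ge\ell$, where $\rho=\varsigma^2=1$. From $1\lesssim\rho\lesssim\rho(0)\sim(A\ell)^{-1}$ and $|\rho'|\lesssim\ell^{-2}$ we get
$$\|\tilde z\|\lesssim A^{-5},\quad\|\tilde z_t\|\lesssim A^{-4},\quad\|\tilde g\|_{L^\infty}\lesssim A^{28},\quad\tilde z_2(t,0)=\sqrt2\gamma(t).$$

Now let $(z,g)$ be any smooth solution of the subsystem. Define the skew-adjoint operator $\sK y=z\,\pa_X^{-1}(z^*y)$, where $\pa_X^{-1}$ is convolution with $\frac12{\rm sgn}$. Its norm is at most $\|z\|^2$. If $y_t=\sA y$, then $(z^*y)_t=-(z^*\sJ y)_X$, so $(\pa_t-\sA)\sK y=[\sJ,zz^*]y$. Hence $\sB=\sA+\frac12\sK$ commutes with $\pa_t-\sA$. It follows that $\|\sB z\|$ is conserved and that
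\begin{equation}\label{lax}
z(t)={\sf W}(t)e^{(t-s)\sB(s)}z(s),\qquad{\sf W}_t=-\tfrac12\sK{\sf W},\quad{\sf W}(s)=1,
\end{equation}
with unitary ${\sf W}$.

We take the data $(\tilde z(0),\tilde g)$. Then $\|z\|\lesssim A^{-5}$, $\|z_t\|\lesssim A^{-4}$, and (\ref{lax}) gives $\|z-\tilde z\|\lesssim A^{-15}$. The inequalities
$$\|z\|_{L^\infty}^2\lesssim\|z\|(\|z_t\|+\|g\|_{L^\infty}\|z\|),\qquad\|g-\tilde g\|_{L^\infty}\le\sup_t\|z\|^2_{L^\infty}$$
show that both left sides are $\lesssim A^{18}$. In particular the solution exists on $[0,1]$. The equations now give $\|(z-\tilde z)_X\|\lesssim A^{13}$, hence $\|z-\tilde z\|_{L^\infty}\lesssim A^{-1}$.

For the linearized flow we differentiate (\ref{lax}) with respect to the data at time $s$, and denote variations by a dot. The function $y=e^{(t-s)\sB(s)}z(s)$ has constant $\|\sB(s)y\|$, so $\|y\|_{H^1}\lx1$. Duhamel's formula gives $\|\dot y\|\lx\|\dot z(s)\|+\|\dot g(s)\|$. Also $\|\dot{\sf W}(t)\|\lesssim\|z\|\int_s^t\|\dot z\|$. This bounds $\dot z$, and then $\dot g$ by integration.

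Finally, $\pa_X^k(z,g)$ solves the linearized system with a source. For $k=2$ the source has norm $\lesssim\|\pa_X(z,g)\|^{3/2}\|\pa_X^2(z,g)\|^{1/2}$, and for $k\ge3$ it is controlled by lower order norms. This bounds all derivatives.

\medskip
Let $M=A^{C_1}$, with a large absolute constant $C_1$. Let $\chi_0\in C_0^\infty(-7,7)$ equal $1$ on $[-6,6]$, and put
$$g_3^\bg=\chi_0M\tanh MX,\qquad\varphi=(M/2)^{1/2}\,{\rm sech}\,MX .$$
Then $Z^\bg=(z_1^\bg,z_2^\bg,g_1^\bg,g_3^\bg)$, with all other components zero, solves (\ref{env}). Let $\sL$ be the linearization of (\ref{env}) at $Z^\bg$, acting on $Z=(z_0,\dots,z_4,g_0,g_1,g_2)$. Let $e$ be the vector whose only nonzero component is $g_2=\chi_0\varphi$, and put
$$\Lambda Z=\int\big(\bar g_2+(z_3+z_4)/\sqrt2\big)\varphi\,dX .$$

\begin{prop}\label{dich}
(a) The propagator of $\sL$ has norm $\lx w(t)/w(s)$.

(b) Let $\varpi>0$ be nondecreasing, with $w(t)/w(s)\le2\varpi(t)/\varpi(s)$ for $t\le s\le\tau$. On $J=[0,\tau]$ or $J=[0,1]$ we have, for every $\zeta\in{\bf C}$,
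$$\frac{|\zeta|}{\varpi(0)}+\sup_J\frac{\|Z\|}\varpi\lx\frac{\|Z(0)-\zeta e\|}{\varpi(0)}+\frac{|\Lambda Z(\tau)|}{\varpi(\tau)}+\sup_J\frac{\|\sL Z\|}\varpi .$$
In particular $\sL Z=f$ has exactly one solution with $Z(0)\in{\bf C}e$ and $\Lambda Z(\tau)=0$.

(c) The solution of $\sL Z^*=0$, $Z^*(0)=w(0)e$ is real, has only the components $z_3^*,z_4^*,g_2^*$, and satisfies $\Lambda Z^*(\tau)=1+O(A^{-1})$. With $\kappa=\varphi(0)/2$ and $k(t)=\kappa^{-1}\pa_tg_2^*(t,0)$ we have $\|k-w'\|_{L^1(0,1)}\lesssim A^{-1}$.
\end{prop}
\pf The operator $\sL$ splits into three blocks. The block $(z_1,z_2,g_1)$ was treated in Lemma \ref{pump}. The block $(z_0,g_0)$ conserves $\|z_0\|^2+\|g_0\|^2$. With $y=(z_3,z_4)^T$, $g=\bar g_2$ and $p=z_2^\bg$, the third block is
$$y_t=\sA y+(pg,0)^T,\qquad g_t=py_1,$$
where $\sA$ is now formed with $g_3^\bg$. Data and sources supported in $|X|\ge5$ never meet $p$ and evolve isometrically. Those supported in $|X|\le5$ remain in $|X|\le6$. We may therefore omit $\chi_0$.

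On the components $y_1\pm y_2$ the operator $-\sA^2$ then equals $-\pa_X^2+M^2-2M^2{\rm sech}^2MX$ and $-\pa_X^2+M^2$. So the kernel of $\sA$ is spanned by $(\varphi,\varphi)$, and $\|\sA^{-1}\Pi\|\le1/M$, where $\Pi$ projects onto its orthogonal complement. Write $y=\alpha(\varphi,\varphi)^T+\Pi y$ and put
\begin{gather*}
\tilde y=\Pi y+\sA^{-1}\Pi(pg,0)^T,\qquad\tilde g=g-p(\sA^{-1}\Pi y)_1=\beta\varphi+g^\perp,\\
\lambda_\pm=\beta\pm\sqrt2\alpha,
\end{gather*}
with $g^\perp\perp\varphi$. The corrections in $\tilde y$ and $\tilde g$ are $O(A^C/M)\|Z\|$, and $\|(p-p(t,0))\varphi\|\le A^C/M$, with $C$ independent of $M$. So for large $C_1$
\begin{equation}\label{diag}
\pa_t\lambda_\pm=\pm\gamma\lambda_\pm,\qquad\tilde y_t=\sA\tilde y,\qquad g^\perp_t=0,
\end{equation}
up to errors $O(A^{-1}\|Z\|+\|\sL Z\|)$. Also $\lambda_+=\Lambda Z+O(A^{-1}\|Z\|)$.

Forward integration gives (a), for this block with an absolute constant. For (b) we integrate $\lambda_+$ from $t=\tau$ and the other components from $t=0$. We use $|\zeta|\lesssim|\lambda_+(0)|+\|Z(0)-\zeta e\|$ and absorb the errors. The estimate shows that the real-affine map $\zeta\mapsto\Lambda Z(\tau)$ is injective, hence bijective.

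In (c), (\ref{diag}) gives $\lambda_+=w(1+O(A^{-1}))$, $|\lambda_-|\lesssim e^{-A}+w/A$ and $\|\Pi y\|\lesssim w/A$. The forward estimate for $Z^*_t$ gives $\|\sA y\|\le A^Cw$ with $C$ independent of $M$. Hence $\|\pa_X\Pi y\|\lesssim Mw/A$ and $\|\Pi y\|_{L^\infty}\lesssim\varphi(0)w/A$. Therefore
$$z_3^*(t,0)=\varphi(0)\big(2^{-3/2}w+O(e^{-A}+w/A)\big).$$
Multiplication by $p(t,0)=\sqrt2\gamma+O(A^{-1})$ proves the last claim.

\medskip
\noindent{\bf Remark:} For solutions with $Z(0)\in{\bf C}e$ the bounds extend to all derivatives, given corresponding bounds on the source. Indeed, (b) applies inductively to $\pa_X^jZ$, because $|\Lambda\pa_X^jZ|\lx\|Z\|$. Time derivatives are read off from the equation.

\section{Bounds for the linearized flow}
Put $V^\bg=\cE Z^\bg$ and $P=P_{\le N^{1/2}}$. We call $\xi_0,\dots,\xi_4$ the {\em carriers} of $u$, and we call $\pm(2N-2j-1)$, $j=0,1,2$, the carriers of $n_{c_j}$. Let $\chi$ be the Fourier projection onto the $N^{-1/2}$-neighbourhoods of the carriers. Then $\chi D=\cE Z$ with $\|Z\|\sim\|\chi D\|_{\cH}$, and we write $\Lambda D:=\Lambda Z$.

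Let $\tilde e$ be a smooth truncation of $e$ to $X$-frequencies $\lesssim N^{1/4}$. The data $e_\zeta=\cE(\zeta\tilde e)|_{t=0}$, $\zeta\in{\bf C}$, are called {\em seeds}.

\begin{prop}\label{dec}
Let $w_0>0$ satisfy $0\le w_0'\le A^{1/4}w_0$, and let $U$ satisfy $\|U\|_{\cX^1}\lx1$ and $\|\Sigma_U(t,s)\|\lx w_0(t)/w_0(s)$. Let $J=[0,\tau]$ or $[0,1]$, and assume $\|W-U-V^\bg\|_{\cX(J)}\le N^{-\delta/2}$.

(a) On $J$ we have $\|\Sigma_W(t,s)\|\lx(w_0w)(t)/(w_0w)(s)$.

(b) For $\varpi=w_0$ and for $\varpi=w_0w$,
$$\frac{|\zeta|}{\varpi(0)}+\Big\|\frac D\varpi\Big\|_{\cX(J)}\lx\frac{\|D(0)-e_\zeta\|_{\cH}}{\varpi(0)}+\frac{|\Lambda D(\tau)|}{\varpi(\tau)}+\Big\|\frac{\cL_WD}\varpi\Big\|_{\cY(J)} .$$
In particular, given $f$ and $D_0$, exactly one solution of $\cL_WD=f$ has $\Lambda D(\tau)=0$ and $D(0)-D_0$ a seed.
\end{prop}
\pf We write $\approx$ for equality up to operators $\cX\to\cY$ of norm $\lx N^{-1/30}$. All operators below commute with multiplication by functions of $t$. Lemma \ref{bil} gives
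\begin{equation}\label{low}
\cN(U,\cdot)\approx P\cN(U,\cdot)\approx\cN(U,P\,\cdot).
\end{equation}

Next we consider $\cB=2\cN(V^\bg,\cdot)$. Up to a negligible error we may truncate (an extension of) $Z^\bg$ to $(t,X)$-frequencies $\le N^{1/4}$. Then $\cB$ is a finite sum of terms, each containing one oscillation of $V^\bg$. Such a term links Schr\"odinger frequencies $\xi,\xi'$ and a frequency $\eta=\xi-\xi'$ of $n_c$, $c=\pm1$. Put
\begin{equation}\label{res}
\Omega=\eta(\xi+\xi'-c).
\end{equation}
If $|\Omega|\gg N^{1/4}$, the input or the output has modulation $\gtrsim|\Omega|$. On $L^2_t\cH$ the term has norm $\lx(\langle\eta\rangle/N)^{1/2}$, for $\eta$ in a dyadic block. Hence the following regions contribute $\lx N^{-1/5}$:
\begin{itemize}
\item $|\eta|\le1$;
\item $|\eta|\gg N$, where $|\Omega|\sim\eta^2$;
\item $|\eta|\lesssim N$ and $|\Omega|\gtrsim N^{1/2}$.
\end{itemize}
One of the three frequencies belongs to $V^\bg$. So what remains is the region $|\eta|\sim N$, $|\xi+\xi'-c|\le N^{-1/2}/4$. There the frequencies are close to $\xi_j,\xi_{j+1}$ and $\pm(\xi_j-\xi_{j+1})$ for some $0\le j\le3$, and both input and output lie in the range of $\chi$. These interactions are exactly the couplings of $\sL$. Let $\cB^r$ be the operator which keeps only them, defined on functions with spectrum within $1/4$ of the carriers. We have shown $\cB\approx\chi\cB\approx\cB^r\chi$.

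Together with (\ref{low}) and the hypothesis on $W$, this shows that the three functions
$$\cL_UPD,\qquad\cL_0(1-P-\chi)D,\qquad f_1:=(\cL_0-\cB^r)\chi D,$$
divided by $\varpi$, have $\cY$-norm $\lesssim\|(\cL_WD)/\varpi\|_{\cY}+N^{-\delta/2}\|D/\varpi\|_{\cX}$. To the first two we apply Lemma \ref{wt}.

For the third let $\cL_0Y=f_1$ with zero data, so that $\|Y/\varpi\|_{\cX}\lx\|f_1/\varpi\|_{\cY}$. Then $\chi D-Y=\cE Z$ has spectrum within $2N^{-1/2}$ of the carriers, and $(\cL_0-\cB^r)\cE Z=\cB^rY$. Comparison of the symbols gives
$$\|\sL Z\|\lx\|Y\|_{\cH}+N^{-1/2}\|Z\| .$$
Proposition \ref{dich}(b) bounds $|\zeta|$ and $\chi D/\varpi$ in $L^\infty_t\cH$; here $\|\tilde e-e\|\le N^{-1}$. Since $\cB^r$ has norm $\lx1$ on $\cH$, the $\cX$-bound follows from (\ref{duh}). We add the three estimates and absorb the terms carrying a negative power of $N$. This proves (b), solvability following as in Proposition \ref{dich}. The same argument from the initial time $s$, with $\varpi=w_0w$ and Proposition \ref{dich}(a), proves (a).

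\section{Approximate solutions}
We first treat the amplifier alone, in an idle state ($\sigma=0$) and an excited state ($\sigma=1$). A {\em harmonic of order} $r$ is a function
$$\alpha(t,X)\,e^{i((pN+p')x-(qN^2+q'N)t)},$$
where $p,p',q,q'$ are bounded integers and $\alpha$ is supported in $|X|\le7+t$ and is $\lx N^{-r}$ with all derivatives. In a {\em wave train} $(v,\nu_+,\nu_-)$, the function $N^{1/2}v$ is a finite sum of harmonics with $q=1$ and $p$ odd, and $\nu_\pm$ are real finite sums of harmonics with $q=0$ and $p$ even. The map $\cN$ takes wave trains to wave trains and adds the orders.

On a harmonic, $\cL_0$ acts as multiplication by $i\Delta$ plus an operator which preserves the order. Here
$$\Delta=(p^2-1)N^2+(2pp'-q')N\ \mbox{ in }v,\qquad\Delta=(\pm p-q')N\ \mbox{ in }\nu_\pm .$$
The harmonic is called {\em resonant} if $\Delta=0$. Otherwise $|\Delta|\gtrsim N$.

\begin{lemma}\label{wkb}
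There are wave trains $V^0,V^1$ with residuals of order $10$ such that:

(i) $V^\sigma-V^\bg-\sigma N^{-\delta}\cE Z^*$ consists of resonant harmonics of order $2\delta$ and nonresonant harmonics with amplitudes $\lx|\Delta|^{-1}$;

(ii) the harmonics with $p=0$ have order $2$;

(iii) the amplitudes of $V^1-V^0$ and their derivatives are $\lx w(t)$.
\end{lemma}
\pf We start from $V^\bg+\sigma N^{-\delta}\cE Z^*$. By (\ref{res}), three resonant harmonics with $p\ne0$ interact resonantly only if $\xi+\xi'=c$. By (\ref{env}) the residual therefore has a resonant part of order $2\delta$. Its nonresonant part has order $0$.

A nonresonant residual of order $r$ is removed by division by $i\Delta$. This creates terms of order $r+1$.

A resonant residual of order $r\ge2\delta$ is removed by a resonant correction of order $r$. Indeed, modulo order $r+1$, the resonant part of $\cL_{V^\bg}$ acts as $\sL$ on the eight harmonics $z_0,\dots,g_2$. On the others it acts as $\pa_t+p\pa_X+ip'^2$ or $\pa_t\pm ip'$. The only further coupling is that the non-oscillating harmonic of $\nu_\pm$ multiplies $z_1^\bg,z_2^\bg$ in the equations for $z_1,z_2$. So we first solve the transport equations with zero data, and then use Proposition \ref{dich}(b) with $\varpi=1$. This creates a nonresonant residual of order $r$ and a resonant one of order $r+\delta$.

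Alternating the two steps finitely often gives the order $10$ and (i). Each step preserves (iii), by Proposition \ref{dich}(b) with $\varpi=w$.

For (ii) note that a harmonic of $(|v|^2)_x$ with $p=0$ has order $1$. If it is resonant, that is $q'=0$, it has order $2$. For either one of its two factors is nonresonant, or both are resonant and then $p'=0$. So all corrections with $p=0$ have order $2$.

\medskip
It follows that $\|V^\sigma-V^\bg\|_{\cX}\lx N^{-\delta}$, and that the frequencies $\le N/2$ of $V^\sigma$ have $\cX$-norm $\le N^{-1/2}$.

We now couple the amplifier to a given pair of solutions.
\begin{Def}
A pair $(U^0,U^1)$ of smooth solutions has level $N$ if, for $\sigma=0,1$,

(L1) $n^\sigma_\pm(0)=\pa_xF^\sigma_\pm(0)$, where $u^\sigma(0)$ and $F^\sigma_\pm(0)$ are Schwartz functions with $W^{100,1}$-norm $\le N^{200}$;

(L2) $\|\Sigma_{U^\sigma}(t,s)\|\le N^3w_N(t)/w_N(s)$;

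(L3) $U^1(0)-U^0(0)$ equals $(0,d,0)$ or $(0,0,d)$, where ${\rm supp}\,\hat d\subset\{N\le|\xi|\le3N\}$ and $\|\langle x\rangle^2d\|\le N^4w_N(0)$.
\end{Def}
Let $(U^0,U^1)$ have a large level $N_0$. Put $w_0=w_{N_0}$ and define $N$ by
\begin{equation}\label{next}
N^{\delta-2}=w_0(0).
\end{equation}
The quantities $A,w,\tau,V^\sigma$ refer to this $N$. Since $\log N\sim A_{N_0}$, every fixed power of $N_0$ is $\le A^{1/100}$ for large $N_0$. In particular $w_0'\le A^{1/4}w_0$. The reflection $x\mapsto-x$ exchanges $n_+$ and $n_-$, so we may assume that the difference of the data is $(0,d,0)$.

First we replace this difference by a source term.
\begin{lemma}\label{forced}
There is $U_*^1$ with $U_*^1(0)=U^0(0)$ and residual $(0,k(t)d(x+t),0)$ such that
$$\|U^1_*-U^1\|_{\cX}\le A^{-1/5},\qquad\|U_*^1-U^0\|_{\cX([0,\tau])}\le N^{-1}.$$
Both $U_*^1$ and $U_*^0:=U^0$ satisfy the hypotheses on $U$ in Proposition \ref{dec}, and their norms listed in the conclusion of Lemma \ref{poly} are $\lx1$.
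\end{lemma}
\pf Put
$$a(t,x)=-d(x-t)+\int_0^td(x-t+2s)k(s)\,ds .$$
Let $U'$ solve the system of Lemma \ref{poly} with this $a$ and the data $U^1(0)$, and put $U_*^1=U'+(0,a,0)$. It has the required data and residual. By Proposition \ref{dich}(c),
$$\|a(t)\|_{L^\infty}\le N_0^Cw_0(0)\big(1-w(t)+A^{-1/2}\big),$$
so $\|a\|_{L^2_tL^\infty_x}\le N_0^Cw_0(0)A^{-1/4}$. The difference $R=U'-U^1$ solves $\cL_{U^1}R=\cN(R,R)+(-iau',0,0)$. By (L2), Lemmas \ref{poly} and \ref{wt} and the contraction principle, $\|R/w_0\|_{\cX}\le N_0^CA^{-1/4}$. The norms of $a$ and $\pa_x^{-1}a$ which occur in Lemma \ref{poly} are $\lx w_0(0)$. This gives the first estimate and the polynomial bounds.

The propagator bound follows from Lemma \ref{wt} for $U^1$, the term $\cN(U_*^1-U^1,\cdot)$ being absorbed. The second estimate follows from (\ref{duh}), because $\tau^\delta N_0^C\ll1$ and the source is $\lx N^{\delta-2}$.

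\medskip
The next proposition shows that the excited amplifier produces this source, with the help of an auxiliary wave which is the same for $\sigma=0$ and $\sigma=1$.

\begin{prop}\label{app}
There are $W^\sigma$, $\sigma=0,1$, with $\|W^\sigma-U_*^\sigma-V^\sigma\|_{\cX}\le N^{-1/3}$, whose residuals $E^\sigma$ satisfy
\begin{equation}\label{acc}
\|E^\sigma\|_{\cY}\lx N^{-2+8\delta},\qquad\|PE^\sigma\|_{\cY}\lx N^{-2}.
\end{equation}
Moreover $\|W^1(0)-W^0(0)\|_{\cH}\le N^{-5}$, and $W^0(0)-U^0(0)$ is a Schwartz function with $L^1$-norm $\le N^2$ and $W^{100,1}$-norm $\le N^{102}$.
\end{prop}
\pf Put $h=-\kappa^{-1}N^{2+\delta}d$, always evaluated at $x+t$. By (L3) and (\ref{next}), $\|\langle x\rangle\pa_x^jh\|_{L^1}\lx N^{2\delta}$. The auxiliary wave is
$$n_h=-ihe^{i\psi_2}+\mbox{c.c.},$$
a free solution of the equation for $n_-$. Write $U_*^\sigma=(u,n_+,n_-)$, $n=F_x$ and $V^\sigma=(v,\nu_+,\nu_-)$. Let $v^r$ be the resonant part of $v$. Split $\nu_++\nu_-+n_h=\nu_0+\nu$, where $\nu_0$ collects the harmonics with $p=0$.

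{\bf Step 1: Local terms.} A {\em local term} of order $r$ and type $(p,q,q')$ is a function
$$N^{-r}\alpha(t,x)e^{i(pNx-(qN^2+q'N)t)},$$
where $\alpha$ and its derivatives up to order $10$ are $\lx N^{4\delta}$ in $L^\infty_tL^1_x$. Each product below has a factor $u$, $F$, $n$ or $h$, and at most two factors $h$. By Lemma \ref{forced} it is a finite sum of local terms. A factor $v$ now counts as order $\frac12$. The following local terms satisfy (\ref{acc}).
\begin{itemize}
\item[(A)] In all equations: order $\frac52$; order $2$ and type $\ne(0,0,0)$; order $2$ and $\|\alpha\|_{L^2_{xt}}\lx1$.
\item[(B)] In the equation for $u$, if $p\ne0$: order $\frac32$; order $1$ and $q=0$.
\item[(C)] In the equation for $n_\pm$, if $p\ne0$: order $\frac32$; order $1$, $q=0$ and $q'\ne\pm p$; order $\frac12$ and $q\ne0$.
\end{itemize}
To see this, extend $\alpha$ in time, so that $|\hat\alpha(\lambda,\xi)|\lx N^{4\delta}\langle(\lambda,\xi)\rangle^{-10}$. For $p\ne0$ the $P$-part is negligible, and the norm for $n_\pm$ carries a factor $N^{-1/2}$. A modulation of size $N$ or $N^2$ gains $N^{-b'}$ or $N^{-2b'}$. This settles all cases except $q=p^2$ in (B). There the modulation is $N(2p\xi-q')+\lambda+\xi^2$, and we still gain $N^{-b'}$ because $|2p\xi-q'|^{-2b'}$ is locally integrable.

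{\bf Step 2: Correctors.} Let $L=i\pa_t+\pa_x^2$. We put
$$W^\sigma=U_*^\sigma+V^\sigma+(u_1+u_2,\ m_1^++m_2^+,\ n_h+m_1^-+m_2^-+m_3),$$
with the following choices.
\begin{itemize}
\item $u_1=\Phi u$, where $\Phi$ arises from $\nu$ by dividing each term by $-(pN)^2$. It has order $2$, and $Lu_1-\nu u$ has order $1$, $p\ne0$, $q=0$.
\item $u_2$ has order $\frac32$ and is such that $Lu_2-(n+n_h)v^r$ has order $\frac32$. Terms of $(n+n_h)v^r$ with $p=\pm3$ are divided by $-8N^2$. A term with $p=\pm1$ is a harmonic times $N^{-1/2}f$, with $f=n$ or $f=h$. In it we replace $f$ by
$$N^{-1}(2ip\pa_x+q'-2pp')^{-1}f .$$
For $f=n$ we have $q'=2pp'$, and this means $F/(2ipN)$. For $f=h$ it is defined because $\hat h$ vanishes on $|\xi|<N_0$.
\item $m_1^\pm$ arises from $\pm\re(\bar uv)$ by multiplying each term by $p/(qN)$. It has order $\frac32$, and $(\pa_t\pm\pa_x)m_1^\pm\pm\pa_x\re(\bar uv)$ has order $\frac12$, with $p,q$ odd.
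\item $m_2^\pm$ solves $(\pa_t\pm\pa_x)m_2^\pm=f$, $m_2^\pm(0)=0$, where $f$ collects the terms of $\mp\pa_x\re(\bar uu_1+\bar vu_2)$ with $p\ne0$ and $q'=\pm p$. It has order $1$, $q=0$ and even $p\ne0$.
\item $m_3=(h^2+2hg)/(2N^2)$, where $g(t)=\sigma N^{-\delta}g_2^*(t,0)$.
\end{itemize}
The modulations are at most of size $N^2$ in $u_1$, in $m_1^\pm$ and in the terms of $u_2$ with $p=\pm3$ (which have order $\frac52$), and at most of size $N$ in the other terms of $u_2$. So the correctors and $n_h$ together have $\cX$-norm $\le N^{-1/3}$. At $t=0$ they contain $u(0)$ and $F(0)$ without derivatives, and these do not depend on $\sigma$. The assertions about the data follow from this, (L1) and Lemma \ref{wkb}(iii).

{\bf Step 3: The Schr\"odinger equation.} Let $m_j=m_j^++m_j^-$ for $j=1,2$, and $m=m_1+m_2+m_3$. Apart from the residual of $V^\sigma$, the error is
\begin{align*}
&[Lu_1-\nu u]+[Lu_2-(n+n_h)v]-\nu_0u-m(u+v)\\
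&\qquad-(n+\nu+\nu_0+m)(u_1+u_2).
\end{align*}
The two brackets and the terms $m_1u$, $m_2u$, $m_2v$, $(n+\nu)u_2$ fall under (B). The terms $\nu_0u$ and $m_1v$ have order $2$ and do not contain $h$, so they fall under (A). So do all other terms, except possibly the part of type $(0,0,0)$ of $(\nu\Phi+m_3)u$ which contains $h$.

Now $e^{i\psi_2}$ has type $(-2,0,2)$. By Lemma \ref{wkb}(i), the part of $\nu$ of this type is
$$-i\big(h+\sigma N^{-\delta}g_2^*+O(A^CN^{-2\delta})\big)e^{i\psi_2}.$$
Since $h\lx N^{2\delta}$ and $|g_2^*(t,X)-g_2^*(t,0)|\lx|x|/N$, the part of $\nu\Phi$ of type $(0,0,0)$ is $-m_3+O(A^CN^{-2})$. So this part falls under (A) too.

{\bf Step 4: The wave equations.} Apart from the residuals of $V^\sigma$ and $U_*^\sigma$, the error consists of $(\pa_t\pm\pa_x)$ applied to the correctors, and of
$$\pm\pa_x\re\big(\bar uv+(\bar u+\bar v)(u_1+u_2)\big)\pm\tfrac12\pa_x|u_1+u_2|^2 .$$
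By the choice of $m_1^\pm$ and $m_2^\pm$, all terms with $p\ne0$ fall under (C). The terms with $p=0$ have order $3$, except those of $\pa_x\re(\bar vu_2)$, which have order $2$. By (A), only those of type $(0,0,0)$ which contain $h$ matter, and harmonics of $v$ of order $2\delta$ can be ignored.

Among the differences $\phi_i-\phi_j$, $1\le i,j\le4$, only $\phi_2-\phi_3$ has type $(-2,0,2)$. With $z_2=z_2^\bg$ and $z_3=\sigma N^{-\delta}z_3^*$, the relevant terms of $u_2$ are therefore
$$\tfrac12N^{-3/2}(\pa_x^{-1}h)\big(z_3e^{i\phi_2}+z_2e^{i\phi_3}\big).$$
They contribute $N^{-2}hz_2z_3$ to $\pa_x\re(\bar vu_2)$, up to order $3$. Since $z_2^\bg z_3^*=\pa_tg_2^*$, this equals
$$N^{-2}h\,g'(t)=-\sigma k(t)d(x+t)$$
up to order $3$. In the equation for $n_+$ it cancels the residual of $U_*^\sigma$. In the equation for $n_-$ it has the opposite sign and cancels $(\pa_t-\pa_x)m_3=N^{-2}hg'$. This proves (\ref{acc}).

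\section{The iteration process}
\begin{prop}\label{step}
Let $(U^0,U^1)$ have level $N_0$, where $N_0$ exceeds an absolute constant, and define $N$ by (\ref{next}). Then there is a pair $(\tilde U^0,\tilde U^1)$ of level $N$ with
\begin{equation}\label{st}
\|\tilde U^\sigma-U^\sigma-V^\bg\|_{\cX}\le2A^{-1/5},\qquad\|(\tilde U^1-\tilde U^0)(\tau)\|_{\cH}\gtrsim N^{-\delta},
\end{equation}
where $V^\bg$ is possibly reflected.
\end{prop}
\pf We fix $\sigma$ and omit it. First we remove the larger, high frequency part of the residual. By Proposition \ref{dec}, with $0$ and $1$ in place of $U$ and $w_0$, there is $R_0$ such that $\cL_VR_0=-E$, $R_0(0)$ is a seed, $\Lambda R_0(\tau)=0$ and $\|R_0\|_{\cX}\lx N^{-2+8\delta}$. We have
$$\cL_0PR_0=-PE+2P\cN(V,R_0),\qquad PR_0(0)=0 .$$
By Lemma \ref{bil}, $P\cN(V,\cdot)$ has norm $\lx N^{-1/30}$. As $8\delta<1/30$, it follows that $\|PR_0\|_{\cX}\lx N^{-2}$. The residual of $W'=W+R_0$ is
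$$E'=-2\cN(W-V,R_0)-\cN(R_0,R_0).$$
By (\ref{low}) for $U_*$ and Proposition \ref{app}, $\|E'\|_{\cY}\lx N^{-2}$.

Let $\tilde U_0$ arise from $W^0(0)$ by subtracting $P_{\le N^{-20}}$ of the wave components of $W^0(0)-U^0(0)$. Then $\|\tilde U_0-W^\sigma(0)\|_{\cH}\le2N^{-5}$ for both $\sigma$. Moreover $\tilde U_0+e_\zeta$ satisfies (L1) for $|\zeta|\le1$, because $\pa_x^{-1}P_{>N^{-20}}$ has norm $\lesssim N^{20}$ on $L^1$. We now solve
$$\cL_{W'}R=-E'+\cN(R,R),\qquad\Lambda R(\tau)=0,$$
with $R(0)=\tilde U_0-W(0)$ plus a seed. Proposition \ref{dec}(b), with $U=U_*$ and $\varpi=w_0$, and the contraction principle give a solution with
$$\|R\|_{\cX}\lx\|R/w_0\|_{\cX}\lx N^{-2}/w_0(0)=N^{-\delta}.$$
Thus $\tilde U^\sigma=W'+R$ is an exact solution with Schwartz data $\tilde U_0+e_{\zeta^\sigma}$, $|\zeta^\sigma|\le1$. It is smooth, by uniqueness in $\cX$, and
$$\|\tilde U^\sigma-U_*^\sigma-V^\bg\|_{\cX}\lx N^{-\delta}.$$
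This gives (L1) and the first estimate in (\ref{st}). Proposition \ref{dec}(a) gives (L2), since $N^{-2}\le w_0\le1$.

Let $D=\tilde U^1-\tilde U^0$. By Lemmas \ref{wkb} and \ref{forced} and Proposition \ref{dich}(c),
$$\Lambda D(\tau)=\Lambda(W^1-W^0)(\tau)=N^{-\delta}(1+o(1)),$$
which proves the second estimate in (\ref{st}). Finally $\cL_{\bar W}D=0$ with $\bar W=\frac12(\tilde U^0+\tilde U^1)$, and $D(0)=e_\zeta$ with $\zeta=\zeta^1-\zeta^0$. By Lemma \ref{forced}, Proposition \ref{dec}(b) applies on $[0,\tau]$ with $U=U^0$. The weight $\varpi=w_0w$ gives $|\zeta|\lx w(0)$. Since $\|\langle x\rangle^2e_\zeta\|\lx N^{5/2}|\zeta|$, this proves (L3).

\begin{theorem}\label{T3}
Let $-1\le l<-1/2$. There is a dense set of data in $\HH^l$ each of which has two solutions in $\HH^l$ that do not agree on any interval $[0,T]$, $T>0$.
\end{theorem}
\pf Take a solution $U$ for which $u(0)$ and $F_\pm(0)$ are Schwartz functions, with $n_\pm=\pa_xF_\pm$. The corresponding data $(u,\,n_++n_-,\,\pa_x(n_--n_+))(0)$ are dense in $\HH^l$. The pair $(U,U)$ has level $N_0$ for every large $N_0$, with $d=0$. Proposition \ref{step} produces pairs $(U^0_j,U^1_j)$ of levels $N_j$, $j\ge1$, where $A_j:=A_{N_j}\ge N_{j-1}^{100}$.

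By Lemma \ref{pump}, $V^\bg$ has norm $\lesssim A^{-5}+A^CN^{l+1/2}$ in $C^0([0,1],L^2\times H^l\times H^l)$. So by (\ref{st}) both sequences $U_j^\sigma$ converge in this space, and the limits are arbitrarily close to $U$ if $N_0$ is large. By (L3) they have the same data. By Theorem \ref{T1}(a) they extend to global solutions.

The term $V^\bg$ in (\ref{st}) does not depend on $\sigma$. Hence $U_j^1-U_j^0$ converges even in $C^0([0,1],\cH)$. At the time $\tau_{N_j}$ the limit has norm at least
$$cN_j^{-\delta}-C\sum_{i>j}A_i^{-1/5}>0 .$$
Since $\tau_{N_j}\to0$, the theorem follows.

\medskip
\noindent{\bf Remark:} By Theorems \ref{T2} and \ref{T3}, for no $l<-1/2$ does the solution map extend continuously to all of $\HH^l$, even locally in time. Thus $l=-1/2$ in \cite{CHT} is the exact threshold for well-posedness on the whole space, and $l=-1$ is the exact threshold for Theorem \ref{T1}. We make no claim about the persistence of $H^s$-regularity of $u$, $s>0$, for such rough waves.

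\end{document}
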